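\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
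\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\git}{/\!\!/}

\begin{document}
\title{Piecewise polynomial branching laws\\ for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for \emph{every} pair $G\supset G'$ of real reductive groups, the branching multiplicities $[\Pi|_{G'}:\pi]$ are piecewise polynomial in coherent families, with finitely many rational walls that depend only on the complexified pair. Finitely many polynomials account for all the finite multiplicities of the pair. Their degrees are at most the complexity, and this bound is sharp.
\end{abstract}

\section{Introduction}

The general theory of multiplicities in branching problems \cite{KO,K14,K22,K23,Ki} says when the multiplicities of a restriction are finite and when they are bounded. This article describes how they depend on the two representations. Our main result assumes neither finiteness nor sphericity.

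\begin{theorem}\label{thm:main}
Let $G_\C\supset G'_\C$ be connected complex reductive groups, and $c$ the complexity of the pair. There is an integer $N>0$ with the following property. For any real forms $G\supset G'$ and any coherent families $\{\Pi_\lambda\}$ of $G$ and $\{\pi_\nu\}$ of $G'$, the function
\[
(\lambda,\nu)\longmapsto[\Pi_\lambda|_{G'}:\pi_\nu]
\]
is, on each $N$-cell, either identically zero, or identically infinite, or a polynomial of degree at most $c$ having no zero on the cell.

The same holds for $\dim\Ext^i_{\fg',K'}((\Pi_\lambda)_K,(\pi_\nu)_{K'})$ for every $i\ge0$.
\end{theorem}

Here are the definitions. A \emph{real form} of $G_\C$ is a Lie group $G$ that maps with finite kernel onto an open subgroup of the real points of $G_\C$, for some real structure. German letters denote complexified Lie algebras, and $K\supset K'$ are maximal compact subgroups. We write $\Irr(G)$ for the set of irreducible Casselman--Wallach representations \cite[Chap.~11]{Wa}, and $\Pi_K$ for the $(\fg,K)$-module of $\Pi$. The \emph{multiplicity} $[\Pi|_{G'}:\pi]\in\N\cup\{\infty\}$ is the dimension of the space of continuous $G'$-homomorphisms $\Pi\to\pi$. The \emph{complexity} $c$ is the codimension of a generic orbit of a Borel subgroup of $G'_\C$ in the flag variety of $G_\C$.

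Fix maximal tori $J\supset J'$ of $G_\C\supset G'_\C$, with character lattices $\Lambda,\Lambda'$, Weyl groups $W,W'$, and positive roots. A weight $\lambda\in\fj^*$ is \emph{dominant} if no positive coroot takes a negative integral value on it. Suppose $\Pi\in\Irr(G)$ has regular dominant infinitesimal character $\lambda_0$. Its \emph{coherent family} consists of the Jantzen--Zuckerman translates $\Pi_\lambda$ of $\Pi$ to the dominant weights $\lambda\in\lambda_0+\Lambda$. Each $\Pi_\lambda$ is irreducible or zero, and every irreducible representation, singular or not, belongs to such a family \cite{BB,V}.

To define the cells, choose a finite set $\mathcal E\subset\fj'$ of cocharacters which contains a basis of every subspace of $\fj'$ cut out by a set of roots of $\fg$. Let $\cB$ be the set of linear forms on $\fj^*\oplus\fj'^*$ consisting of the coroots of $\fg$ and $\fg'$ and the forms
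\begin{equation}\label{eq:forms}
(\lambda,\nu)\longmapsto\lambda(wE)-\nu(w'E)\qquad(E\in\mathcal E,\ w\in W,\ w'\in W').
\end{equation}

\begin{definition}\label{def:cell}
Two points $x,y$ lie in the same \emph{$N$-cell} if $x-y\in N(\Lambda\oplus\Lambda')$ and if, for each $\beta\in\cB$ with $\beta(x)\in\frac1N\Z$, the numbers $\beta(x)$ and $\beta(y)$ are equal, or both greater than $N$, or both less than $-N$.
\end{definition}

The parameter set of a pair of coherent families is a finite union of $N$-cells. Thus Theorem \ref{thm:main} implies that both the existence of a non-zero symmetry breaking operator $\Pi_\lambda\to\pi_\nu$ and the finiteness of the multiplicity are decided by finitely many linear inequalities and congruences.

\begin{example}
For tensor products of representations of a semisimple group $G'$, one can take the forms \eqref{eq:forms} to be
$\lambda_1(w_1\omega)+\lambda_2(w_2\omega)-\nu(w_3\omega)$, with $\omega$ a multiple of a fundamental coweight. These are the linear forms that occur in the Horn inequalities for compact groups \cite{BS}. The complexity is the number of positive roots minus the rank. So tensor product multiplicities are piecewise constant for the real forms of $SL(2,\C)$, and piecewise linear, where finite, for those of $SL(3,\C)$.
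\end{example}

There are in general uncountably many coherent families. Our second theorem is uniform over all of them.

\begin{theorem}\label{thm:finite}
For given $G\supset G'$, the polynomials that express $[\Pi_\lambda|_{G'}:\pi_\nu]$ in Theorem \ref{thm:main} can be taken from one finite set of polynomials with rational coefficients. Moreover, there is $C>0$ such that
\begin{equation}\label{eq:growth}
[\Pi|_{G'}:\pi]=\infty\quad\text{or}\quad[\Pi|_{G'}:\pi]\le C(1+|\re\lambda|+|\re\nu|)^c
\end{equation}
for all $\Pi\in\Irr(G)$ and $\pi\in\Irr(G')$, with infinitesimal characters $\lambda$ and $\nu$. The same holds for $\dim\Hom_{\fg',K'}(\Pi_K,\pi_{K'})$.
\end{theorem}

The exponent $c$ cannot be lowered, even for finite-dimensional representations \cite{T}. The uniform bound of Kobayashi--Oshima \cite[Thm.~D]{KO} concerns the pairs with $c=0$, and \eqref{eq:growth} extends that bound to every complexity.

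For a single ``small'' representation the exponent improves. Let $\mathcal V(\Ann\Pi)\subset\fg^*$ be the associated variety of the annihilator of $\Pi$, and put
\[
d(\Pi):=\tfrac12\dim\bigl(\{\xi\in\mathcal V(\Ann\Pi):\xi|_{\fg'}\text{ is nilpotent}\}\git G'_\C\bigr).
\]

\begin{corollary}\label{cor:small}
Let $\Pi\in\Irr(G)$ have dominant infinitesimal character $\lambda$.

\noindent{\rm(1)} The finite multiplicities $[\Pi|_{G'}:\pi]$ are $O((1+|\re\nu|)^{d(\Pi)})$, uniformly in $\pi\in\Irr(G')$.

\noindent{\rm(2)} Suppose $\sup_\pi[\Pi|_{G'}:\pi]<\infty$. Then there is $N$ such that, for every coherent family $\{\pi_\nu\}$, the multiplicity $[\Pi|_{G'}:\pi_\nu]$ depends only on the $N$-cell of $(\lambda,\nu)$.
\end{corollary}

The hypothesis of (2) holds, for instance, for minimal representations and all symmetric pairs \cite{K23}.

We compare these results with earlier work. For compact groups, piecewise polynomiality is classical, see Heckman \cite{H} and Meinrenken--Sjamaar \cite{MS}. For $G'=K$ it is visible in Blattner's formula. For non-compact $G'$, the behaviour of multiplicities under translation was studied recently for two series of pairs with $c=0$. Harris--Kobayashi--Speh \cite{HKS} and Kobayashi--Speh \cite{KS} treat real forms of $(GL_{n+1},GL_n)$. Kobayashi \cite{K26} proves for real forms of $(O_{n+1},O_n)$ that the multiplicity can change only across certain hyperplanes, which he calls \emph{fences}, and he points out that a systematic understanding of the global structure of multiplicities has been lacking. Theorem \ref{thm:main} shows that fences exist for every pair, once constants are replaced by polynomials. For the orthogonal pairs the result of \cite{K26} is more precise than ours, because we do not compute $N$.

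The proof assembles the multiplicity spaces of a coherent family into one graded module over an algebra $\cA$ of differential operators, which depends only on $(G_\C,G'_\C)$. It then has three parts:

\par$\bullet$ invariant theory gives the directions of the walls (Section \ref{sec:git});
\par$\bullet$ reduction modulo $p$ shows that translation is invertible away from finitely many rational walls (Section \ref{sec:b});
\par$\bullet$ a vanishing theorem shows that the multiplicity agrees with its Hilbert polynomial all the way up to these walls (Section \ref{sec:ray}).

Several of the tools are borrowed. Theorem \ref{thm:b} generalizes the ``universal scalar identities'' of \cite{HKS,K26}, and is an analogue of the $b$-functions in several variables of Sabbah \cite{S}. Similar walls govern localization for quantized symplectic varieties, see McGerty--Nevins \cite{MN} and Losev \cite{L}. The use of $p$-curvature to prove rationality goes back to Katz \cite{Ka}. Section \ref{sec:ray} uses local cohomology in the manner of Artin--Zhang \cite{AZ}.

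Section \ref{sec:pre} constructs $\cA$ and collects the known results that we need. The three statements above are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

This section reformulates the main results in terms of invariant functionals and introduces the algebra $\cA$.

\subsection{Invariant functionals}\label{sec:GH}

Let $G$ be a real form of $G_\C$, and $H_\C\subset G_\C$ a reductive subgroup, possibly disconnected. Let $H\subset G$ be a real form of $H_\C$ with Zariski dense image, such that $K_H=K\cap H$ is maximal compact in $H$. A superscript $H$ denotes $H_\C$-invariants. We put
\[
m(\Pi):=\dim\Hom_H(\Pi,\C),\qquad m_i(\Pi):=\dim H_i(\fh,K_H;\Pi_K).
\]
The first number is the multiplicity of $\Pi$ in $C^\infty(G/H)$.

Choose $J$ to contain a maximal torus $J_H$ of $H_\C$. Let $\mathcal E\subset\fj_H$ be a finite set of cocharacters containing a basis of every subspace of $\fj_H$ cut out by roots of $\fg$. From now on, $\cB\subset\fj$ is the union of $W\mathcal E$ and the set of coroots, and $N$-cells in $\fj^*$ are defined by $\cB$ and $\Lambda$ as in Definition \ref{def:cell}. Let $c$ be the codimension of a generic $H_\C$-orbit in the flag variety $X$ of $G_\C$.

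\begin{theorem}\label{thm:GH}
{\rm(1)} There is $N$, depending only on $(G_\C,H_\C)$, such that for every coherent family and on every $N$-cell, each of the functions $m(\Pi_\lambda)$ and $m_i(\Pi_\lambda)$ is identically zero, identically infinite, or a polynomial of degree at most $c$ without zeros on the cell.

\noindent{\rm(2)} For given $(G,H)$, the polynomials for $m$ and $m_0$ can be taken from a finite set of polynomials with rational coefficients. The finite values of $m$ and $m_0$ on $\Irr(G)$ are $O((1+|\re\lambda|)^c)$.
\end{theorem}

This implies Theorems \ref{thm:main} and \ref{thm:finite}. Indeed, apply it to $(G\times G',\operatorname{diag}G')$ and to $\Pi\mathbin{\widehat\otimes}\pi^\vee$. One has $[\Pi|_{G'}:\pi]=m(\Pi\mathbin{\widehat\otimes}\pi^\vee)$, see \cite{K14}, and $\Ext^i_{\fg',K'}(\Pi_K,\pi_{K'})$ is dual to $H_i(\fg',K';\Pi_K\otimes\pi^\vee_{K'})$. The contragredients $\pi_\nu^\vee$ form a coherent family with parameter $-w_0'\nu$, where $w'_0\in W'$ is the longest element. This explains the sign in \eqref{eq:forms}.

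\subsection{Differential operators on the base affine space}

Let $B=JU$ be the Borel subgroup of the negative roots, and $Y=G_\C/U$. This is a $J$-torsor over $X$. Let $\cD$ be the algebra of algebraic differential operators on $Y$, with the order filtration $F_\bullet$, and let $A=\C[T^*Y]$. The action of $J$ grades both algebras by $\Lambda$.

\begin{fact}[{Ginzburg--Riche \cite[Sect.~3]{GR}}]\label{fact:GR}
The algebra $A$ is finitely generated, and $\gr\cD=A$. As a filtered algebra, $\cD_0=U(\fg)\otimes_{Z(\fg)}S(\fj)$.
\end{fact}

We normalize the grading and the embedding $\fj\subset\cD_0$ so that $Z(\fg)\to S(\fj)$ is the Harish-Chandra homomorphism, and
\begin{equation}\label{eq:shift}
P\,d=d\,P(\,\cdot+\mu)\qquad(P\in S(\fj),\ d\in\cD_\mu).
\end{equation}
Since $H_\C$ is reductive, $(\fh\cD)^H=(\cD\fh)^H$ is an ideal of $\cD^H$. We put
\[
\cA:=\cD^H/(\cD\fh)^H,\qquad \bar A:=A^H/(A\fh)^H.
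\]
Then $\bar A$ is a finitely generated graded Poisson algebra, and $\gr\cA$ is a quotient of it. By \eqref{eq:shift}, $\fj$ is central in $\cA_0$. We write $\fm_\lambda\subset S(\fj)$ for the maximal ideal of $\lambda\in\fj^*$.

A \emph{weight module} is an $\cA$-module $M=\bigoplus_\lambda M_\lambda$ with $\fm_\lambda M_\lambda=0$. It satisfies $\cA_\mu M_\lambda\subset M_{\lambda+\mu}$.

\begin{definition}
A non-zero $\mu\in\Lambda$ is a \emph{step} if $A^H_{\pm k\mu}=(A^H_{\pm\mu})^k$ for all $k\ge1$.
\end{definition}

The algebras $\bigoplus_{k\ge0}A^H_{\pm k\mu}$ are finitely generated, so every non-zero element of $\Lambda$ has a positive multiple that is a step. For a step $\mu$, induction on the order gives $\cA_{k\mu}=(\cA_\mu)^k$.

\subsection{Multiplicity spaces as a weight module}

\begin{proposition}\label{prop:module}
For any coherent family, each of the functions $m(\Pi_\lambda)$ and $m_i(\Pi_\lambda)$ equals $\dim M_\lambda$ for some weight module $M$.
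\end{proposition}

\begin{proof}
By localization \cite{BB}, there is a coherent $K$-equivariant twisted $\cD$-module $\mathcal M$ on $X$ such that $V_\lambda:=\Gamma(X,\mathcal M\otimes\cO(\lambda-\lambda_0))$ equals $(\Pi_\lambda)_K$ for dominant $\lambda$. For every $\lambda\in\lambda_0+\Lambda$ this is a $(\fg,K)$-module of finite length, and we write $\Pi_\lambda$ for its globalization. The sum $V=\bigoplus V_\lambda$ is the space of sections of the pull-back of $\mathcal M$ to $Y$. So it is a $\cD$-module, and $\fj$ acts on $V_\lambda$ by $\lambda$.

The algebra $\cD^H$ acts on $H_i(\fh,K_H;V)$. An element of $(\fh\cD)^H$ comes from an invariant tensor in $\fh\otimes\cD$, so its action on $V$ factors through the action map $\fh\otimes V\to V$. That map induces zero in homology: up to sign, $(E\otimes v)\otimes\omega\mapsto v\otimes(E\wedge\omega)$ is a null-homotopy on the standard complexes. Hence $H_i(\fh,K_H;V)$ is a weight module.

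If $F\subset\cD_\mu$ is a finite-dimensional $G_\C$-submodule, then $F\otimes V_\lambda\to V_{\lambda+\mu}$ is a $(\fg,K)$-map. By the Casselman--Wallach theorem it extends to a continuous $G$-map $F\otimes\Pi_\lambda\to\Pi_{\lambda+\mu}$. Thus $\cD$ acts on $\bigoplus\Pi_\lambda$ by continuous operators, and $\cA$ acts on the sum of the Hausdorff quotients
\[
M_\lambda=\Pi_\lambda\big/\,\overline{\operatorname{span}}\{hv-v:h\in H,\ v\in\Pi_\lambda\}.
\]
The continuous dual of $M_\lambda$ is $\Hom_H(\Pi_\lambda,\C)$.
\end{proof}

\subsection{Two finiteness theorems}

\begin{fact}[Vinberg \cite{Vi}]\label{fact:Vi}
In every irreducible subvariety of $X$ that is stable under the identity component of $H_\C$, the generic orbits have codimension at most $c$.
\end{fact}

\begin{fact}[{Kitagawa \cite{Ki20}, see also \cite[Sect.~1]{Ki}}]\label{fact:Ki}
For given $(G,H)$, the length of the $U(\fg)^H$-module $H_0(\fh,K_H;V)$ is finite and bounded as $V$ runs over the irreducible $(\fg,K)$-modules.
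\end{fact}

Fact \ref{fact:Ki} is not used in the proof of Theorem \ref{thm:main}.

\section{Directions of the walls}\label{sec:git}

This section studies the affine $J$-variety $\mathfrak X=\Spec\bar A$. Each $\beta\in\fj$ defines a function on $\mathfrak X$ of degree $0\in\Lambda$, and $\{\beta,f\}=\kappa(\beta)f$ for $f\in\bar A_\kappa$.

\subsection{Existence of semi-invariants}

\begin{lemma}\label{lem:semi}
Let $x\in\mathfrak X$ and $\mu\in\Lambda$. Suppose $\mu(\beta)=0$ for every $\beta\in\cB$ with $\beta(x)=0$. Then $f(x)\ne0$ for some $n\ge1$ and $f\in\bar A_{n\mu}$.
\end{lemma}

\begin{proof}
Identify $\fg$ with $\fg^*$ by the trace form of a faithful representation of $G_\C$. Then
\[
T^*Y/J=\widetilde\fg:=\{(\fb,\xi)\in X\times\fg:\xi\in\fb\},\qquad A_\kappa=\Gamma(\widetilde\fg,\cO(\kappa)).
\]
Let $\bar\xi$ be the image of $\xi$ in $\fb/[\fb,\fb]=\fj$. Up to sign, the function $\beta$ is $(\beta,\bar\xi)$. Put $Z=\Spec A_0$. The map $\varpi\colon\widetilde\fg\to Z$ is proper and surjective, $Z$ is finite over $\fg$, and $\xi$ and $\bar\xi$ factor through $Z$. The restriction of $x$ to $\bar A_0$ is evaluation on a closed orbit $H_\C z\subset Z$ with $\xi(z)\perp\fh$.

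We first descend $\cO(\mu)$ to a neighbourhood of $z$. Since $\cB$ contains the coroots, $\mu$ is fixed by the stabilizer of $\bar\xi(z)$ in $W$. By averaging, there is a $W$-invariant polynomial $P$ on $\fj$ whose gradient at $\bar\xi(z)$ is $\mu$. Extend $P$ to an invariant polynomial on $\fg$. For $(\fb,\xi)\in\widetilde\fg$, the gradient $\nabla P(\xi)$ lies in $\fb$ and has image $\nabla P(\bar\xi)$ in $\fj$. This is clear for regular semisimple $\xi$, and follows in general by continuity.

Let $F$ be the irreducible $G_\C$-module with extremal weight $\mu$, and put
\[
q:=\prod_{\kappa}(\mu-\kappa)(\nabla P(\bar\xi)),
\]
the product over the weights $\kappa\ne\mu$ of $F$. Then $q(z)\ne0$, because $(\kappa,\mu)<(\mu,\mu)$. On the affine open set $Z_q=\{q\neq0\}$, the number $\mu(\nabla P(\bar\xi))$ is a simple eigenvalue of $\nabla P(\xi)$ on $F$. The eigenlines form an equivariant line bundle $\mathcal L$ on $Z_q$. The eigenline projects isomorphically onto the subquotient of weight $\mu$ in the $\fb$-stable weight filtration of $F$. So $\varpi^*\mathcal L\simeq\cO(\mu)$.

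Next we show that the stabilizer of $z$ in $H_\C$ acts on $\mathcal L_z$ by a character of finite order. It suffices to show that each semisimple element $E$ of its Lie algebra acts by zero. After conjugation by $H_\C$, we may assume $E\in\fj_H$. Let $\mathfrak f\subset\fj_H$ be cut out by the roots that vanish on $E$. As $E$ commutes with $\xi=\xi(z)$, so does $\mathfrak f$. Hence the torus $\exp\mathfrak f$ acts on the projective variety $\varpi^{-1}(z)$, and fixes a point $(\fb,\xi)$. Then $\mathfrak f\subset\fb$, and the projection $\fb\to\fj$ agrees on $\mathfrak f$ with some $w\in W$. For $E'\in\mathfrak f$ we have
\[
(wE',\bar\xi)=(E',\xi)=0.
\]
So the elements of $w(\mathcal E\cap\mathfrak f)\subset\cB$ vanish at $x$. They span $w\mathfrak f$, and therefore $\mu(wE)=0$. This is the scalar by which $E$ acts on $\mathcal L_z$.

For some $n\ge1$, the bundles $\mathcal L^{\pm n}$ now have non-zero invariant sections on the closed orbit $H_\C z$. By reductivity these extend to invariant sections on $Z_q$. Pull them back and multiply by a power of $q$. This gives $f^\pm\in A^H_{\pm n\mu}$ with $f^+(x)f^-(x)=(f^+f^-)(z)\ne0$.
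\end{proof}

\subsection{Weight cones}

A \emph{$\cB$-cone} is a subset of $\Lambda_\R$ defined by conditions of the form $\kappa(\beta)=0$, $\kappa(\beta)\ge0$ or $\kappa(\beta)\le0$, with $\beta\in\cB$. For $x\in\mathfrak X$, let $C_x$ be the convex cone generated by the degrees of the homogeneous functions that do not vanish at $x$.

\begin{lemma}\label{lem:cone}
Each $C_x$ is a $\cB$-cone.
\end{lemma}

\begin{proof}
The span of $C_x$ is the annihilator of the stabilizer $\fj_x\subset\fj$. We claim that $\fj_x$ is spanned by $\cB\cap\fj_x$.

The coordinate ring of the fixed locus of $\exp\fj_x$ is the quotient of $\bigoplus_{\kappa\perp\fj_x}\bar A_\kappa$ by a Poisson ideal. Let $\mathfrak p$ be the prime ideal of a component of this locus through $x$. It is again a Poisson ideal. Let $f\in\bar A_\kappa$ with $f(x)\ne0$, and let $P\in S(\fj)$ lie in $\mathfrak p$. Then $(\partial_\kappa P)f=\{P,f\}\in\mathfrak p$, so $\partial_\kappa P\in\mathfrak p$. In particular, no $\beta\in\cB\setminus\fj_x$ lies in $\mathfrak p$. Choose a point $y$ of the component at which none of these $\beta$ vanishes. By Lemma \ref{lem:semi}, $\fj_y$ is contained in the span of $\cB\cap\fj_x$. Since $\fj_x\subset\fj_y$, the claim follows.

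The cone $C_x$ is polyhedral, and each of its faces is $C_y$ for a point $y$ of the toric variety $\overline{Jx}$. By the claim, the span of $C_x$ is cut out by elements of $\cB$. For the same reason, each facet of $C_x$ is annihilated by some $\beta\in\cB$ that does not annihilate $C_x$. These equations and the corresponding inequalities define $C_x$.
\end{proof}

\subsection{A dimension estimate}

Let $\mathcal N\subset\fg^*$ be the nilpotent cone. For a two-sided ideal $I\subset U(\fg)$ with associated variety $\mathcal V(I)$, put
\[
d(I):=\tfrac12\dim\bigl((\mathcal N\cap\mathcal V(I)\cap\fh^\perp)\git H_\C\bigr).
\]

\begin{lemma}\label{lem:dim}
One has $d(I)\le d(0)\le c$.
\end{lemma}

\begin{proof}
Let $\Phi\subset T^*X$ be the inverse image of $\fh^\perp$ under the Springer map $T^*X\to\mathcal N$. It is the union of the conormal bundles of the $H_\C$-orbits, so $\dim\Phi\le\dim X+c$ by Fact \ref{fact:Vi}.

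Let $T$ be the tangent space of a component of $\Phi$ at a general point. It contains a Lagrangian subspace, so the symplectic form has rank $2(\dim T-\dim X)\le2c$ on $T$. The Hamiltonian vector field of any $f\in S(\fg)^H$ preserves $\Phi$, and hence takes its value in $T$. So the differentials $df|_T$ span a space of dimension at most $2c$. As $\Phi$ maps onto $(\mathcal N\cap\fh^\perp)\git H_\C$, the lemma follows.
\end{proof}

\section{A universal scalar identity}\label{sec:b}

The main result of this section locates the walls.

\begin{theorem}\label{thm:b}
For every step $\mu$, the ideal $\cA_{-\mu}\cA_\mu$ of $\cA_0$ contains a polynomial
\begin{equation}\label{eq:b}
b_\mu=\prod_{j}(\beta_j-r_j),\qquad \beta_j\in\cB,\quad\mu(\beta_j)\ne0,\quad r_j\in\Q.
\end{equation}
\end{theorem}

In other words, there are $d_i^\pm\in\cD^H_{\pm\mu}$ such that $\sum_i\ell\circ d_i^-d_i^+=b_\mu(\lambda)\ell$ for every real form, every coherent family, and every $\ell\in\Hom_H(\Pi_\lambda,\C)$.

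\begin{example}
Let $G_\C=SL(2,\C)$ and $H_\C=J$. Then $\cD$ is the Weyl algebra in two variables $x,y$, and $\lambda=x\partial_x+y\partial_y+1$. In $\cA$ one has $x\partial_x=y\partial_y$, and so $4\,\partial_x\partial_y\cdot xy=(\lambda+1)^2$.
\end{example}

For a step $\mu$, call $\lambda\in\fj^*$ \emph{$\mu$-terminal} if the weight module
\[
M(\lambda,\mu):=\cA/(\cA\fm_\lambda+\cA\cA_\mu)
\]
is non-zero. This is equivalent to $\cA_0\fm_\lambda+\cA_{-\mu}\cA_\mu\ne\cA_0$.

\subsection{Reduction modulo $p$}

Let $Y_k$ be a smooth variety over an algebraically closed field $k$ of characteristic $p$. There is a canonical Frobenius-semilinear ring homomorphism $\iota$ from $k[T^*Y_k]$ to the center of the algebra of crystalline differential operators on $Y_k$. It sends a function $f$ on $Y_k$ to $f^p$, and a vector field $E$ to $E^p-E^{[p]}$, see \cite[Sect.~1.3]{BMR}.

Let $R_\lambda\subset\C$ be the ring generated by the numbers $\lambda(\beta)$, $\beta\in\cB$. For a maximal ideal $\mathfrak n\subset R_\lambda$, put
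\[
\cB_{\mathfrak n}:=\{\beta\in\cB:\lambda(\beta)\bmod\mathfrak n\text{ lies in the prime field}\}.
\]
Both $R_\lambda$ and $\cB_{\mathfrak n}$ depend only on the coset $\lambda+\Lambda$.

\begin{lemma}\label{lem:modp}
Suppose $\lambda$ is $\mu$-terminal. Then there is a non-zero $s\in R_\lambda$ such that, for every maximal ideal $\mathfrak n\not\ni s$, some $\beta\in\cB_{\mathfrak n}$ has $\mu(\beta)\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Characteristic zero.}
Choose $d_1,\dots,d_l\in\cD^H_\mu$ whose symbols $f_i$ generate $A^H_\mu$ over $A_0^H$. The module
\[
\mathcal S:=\cD\Big/\Bigl(\cD\fh+\cD\fm_\lambda+\sum_i\cD d_i\Bigr)
\]
is non-zero, since $\mathcal S^H=M(\lambda,\mu)$. Let $\mathcal Z\subset\Spec A$ be the zero set of $\fh$ and the $f_i$. Since $\mu$ is a step, all of $A^H_{n\mu}$ vanishes on $\mathcal Z$ for $n\ge1$. This has two consequences.

First, let $\delta$ be the product of the $\beta\in\cB$ with $\mu(\beta)\ne0$. It vanishes on $\mathcal Z$ by Lemma \ref{lem:semi}. So for some $e\geq1$,
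\begin{equation}\label{eq:delta}
\delta^e\in\sum_iAf_i+A\fh.
\end{equation}

Second, let $\chi$ be the character of $H_\C\times J$ by which $H_\C$-invariant functions of degree $\mu$ transform, so that $f(gx)=\chi(g)f(x)$. Every point of $\mathcal Z$ is $\chi$-unstable. By the Hilbert--Mumford criterion \cite[Prop.~2.5]{King}, there are finitely many one-parameter subgroups $\gamma_j$ of $H_\C\times J$ with $\langle\chi,\gamma_j\rangle<0$ and
\begin{equation}\label{eq:HM}
\mathcal Z=\bigcup_jH_\C\cdot\{x\in\mathcal Z:\lim_{t\to0}\gamma_j(t)x\text{ exists}\}.
\end{equation}

\emph{Step 2. Spreading out.}
The variety $T^*Y$ is smooth and quasi-affine. So $\Spec A$ is normal, and contains $T^*Y$ as an open set whose complement has codimension at least two.

Choose a regular finitely generated ring $R_\lambda[\frac12]\subset R\subset\C$ over which all the data are defined, including lifts to $\cD$ of generators of $A$. After inverting an element of $R$, the following hold. The model $A_R$ is flat over $R$. The statements of the preceding paragraph, together with \eqref{eq:delta} and \eqref{eq:HM}, hold in every geometric fibre. The fibres of $H_R$ are smooth and reductive. Finally, $\gr\mathcal S_R$ is a non-zero free $R$-module, by generic freeness.

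Let $k$ be an algebraic closure of the residue field of a maximal ideal of $R$, and $p$ its characteristic. By normality, $A_R$ and $A_k$ are the full rings of functions on $T^*Y_R$ and $T^*Y_k$. Comparing symbols, we find that $\gr\cD_R=A_R$, and that $\cD_R\otimes k$ is the full algebra of crystalline differential operators on $Y_k$. It acts on the non-zero module $\mathcal S_k$. This module is $\Lambda$-graded and $H_k$-equivariant, and its generator $v$ is invariant of degree $0$.

\emph{Step 3. Characteristic $p$.}
The ring $\gr\mathcal S_k$ is a quotient of $A_k$ supported on $\mathcal Z_k$. By \eqref{eq:HM}, its $H_k$-invariant elements of degree $n\mu$, $n\ge1$, are nilpotent. The ring $\bigoplus_{n\ge0}(\gr\mathcal S_k)^{H_k}_{n\mu}$ is finitely generated, by the theorems of Nagata and Haboush \cite{Ha}. So it vanishes in large degrees. Hence $\mathcal S_k$ has no invariant vector of degree $n\mu$ for $n\gg0$.

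The central element $\iota(f_i)$ is invariant of degree $p\mu$. So some power of it kills $v$. For $E\in\fh_k$, the element $\iota(E)=E^p-E^{[p]}$ kills $v$. Applying $\iota$ to \eqref{eq:delta}, we conclude that a power of $\iota(\delta)$ kills $v$.

On the other hand, each $\beta\in\cB$ is a cocharacter, so $\iota(\beta)=\beta^p-\beta$. The $\rho$-shift in our normalization of $\fj$ does not affect this formula, as $p$ is odd. Thus $\iota(\delta)$ acts on $v\ne0$ by the scalar $\prod(\lambda(\beta)^p-\lambda(\beta))$, and one of these factors is zero.

By Chevalley's theorem, every maximal ideal of $R_\lambda$ outside some proper closed set lies under a maximal ideal of $R$. This proves the lemma.
\end{proof}

\subsection{Rationality of the walls}

The element $\beta$ in Lemma \ref{lem:modp} may vary with $\mathfrak n$. We use Lemma \ref{lem:cone} to overcome this.

\begin{proposition}\label{prop:rational}
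If $\lambda$ is $\mu$-terminal, then $\lambda(\beta)\in\Q$ for some $\beta\in\cB$ with $\mu(\beta)\ne0$.
\end{proposition}

\begin{proof}
Put $\cB_\Q=\{\beta\in\cB:\lambda(\beta)\in\Q\}$ and $M=M(\lambda,\mu)$. Suppose that $\mu$ vanishes on $\cB_\Q$.

Let $\beta\in\cB\setminus\cB_\Q$. In $\Spec\Z[\lambda(\beta)]$, the closed points whose residue field is not prime are dense. This is clear if $\lambda(\beta)$ is transcendental, and follows from Chebotarev's theorem if it is algebraic. Hence the $\mathfrak n$ with $\beta\notin\cB_{\mathfrak n}$ are dense in $\Spec R_\lambda$. Since $\cB$ is finite, there is a subset $\cB'\not\ni\beta$ which equals $\cB_{\mathfrak n}$ for a dense set of $\mathfrak n$. Taking $\mathfrak n$ of large residue characteristic, we see that $\cB'\supset\cB_\Q$ and that $\beta$ is not in the linear span of $\cB'$.

Choose a step $\theta_\beta$ that vanishes on $\cB'$ but not on $\beta$. By Lemma \ref{lem:modp}, no element of $\lambda+\Lambda$ is $\theta_\beta$-terminal or $(-\theta_\beta)$-terminal. So the set of weights of $M$ is invariant under $\Z\theta_\beta$. Taking a suitable integral combination of the $\theta_\beta$, we obtain $\theta\in\Lambda$ such that the set of weights of $M$ is invariant under $\Z\theta$, and $\theta(\beta)=0$ exactly when $\beta\in\cB_\Q$.

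The ring $\gr M$ is a graded quotient of $\bar A$, and $(\gr M)_\kappa\ne0$ if and only if $M_{\lambda+\kappa}\ne0$. It is non-zero in all degrees $n\theta$. By finite generation, it has a non-nilpotent element of degree $n\theta$ for some $n\ge1$. So $\theta\in C_x$ for some $x\in\Spec\gr M$.

For a large integer $t$, the weights $\mu+t\theta$ and $\theta$ have the same sign on every $\beta\in\cB$. By Lemma \ref{lem:cone}, $\mu+t\theta\in C_x$. Hence $\lambda+n(\mu+t\theta)$ is a weight of $M$ for some $n\ge1$, and so is $\lambda+n\mu$. But $M_{\lambda+n\mu}=0$, because $\cA_{n\mu}=(\cA_\mu)^n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:b}]
In $\cA_0/\cA_{-\mu}\cA_\mu$, invert the central elements $\beta-r$ with $\beta\in\cB$, $\mu(\beta)\ne0$ and $r\in\Q$. The resulting algebra has countable dimension. If it were non-zero, it would have a simple module, on which $\fj$ would act by a weight $\lambda$ by Dixmier's lemma. This $\lambda$ would be $\mu$-terminal and would contradict Proposition \ref{prop:rational}. So a product of the inverted elements is zero in $\cA_0/\cA_{-\mu}\cA_\mu$.
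\end{proof}

\section{Multiplicities along a ray}\label{sec:ray}

Throughout this section, $M$ is an arbitrary weight module. For each step $\mu$ we fix $b_\mu$ as in Theorem \ref{thm:b}. The move from $\lambda$ to $\lambda+\mu$ is \emph{free} if $b_\mu(\lambda)\,b_{-\mu}(\lambda+\mu)\ne0$.

\subsection{Translation and growth}

\begin{lemma}\label{lem:move}
For a free move, $E\mapsto\cA_\mu E$ is an order-preserving bijection from the $\cA_0$-submodules of $M_\lambda$ to those of $M_{\lambda+\mu}$. If one of these two spaces is zero, or is finite-dimensional, then so is the other.
\end{lemma}

\begin{proof}
The inverse is $E'\mapsto\cA_{-\mu}E'$, since $b_\mu$ and $b_{-\mu}$ act on $M_\lambda$ and $M_{\lambda+\mu}$, respectively, by non-zero scalars. Write $b_{-\mu}=\sum_id_i^+d_i^-$ with $d_i^\pm\in\cA_{\pm\mu}$. Then $M_{\lambda+\mu}=\sum_id_i^+M_\lambda$. This and the symmetric identity give the last assertion.
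\end{proof}

\begin{lemma}\label{lem:growth}
Let $\Theta$ be a finite set of steps, $I\subset U(\fg)$ a two-sided ideal, and suppose $\dim M_\lambda<\infty$. Then there is $C$ such that $\dim M_{\lambda'}\le C(1+k)^{d(I)}$ whenever $\lambda'$ is reached from $\lambda$ by $k$ free moves with steps in $\Theta$, and $I^HM_{\lambda'}=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:move}, a composition series of $M_\lambda$ is carried along the path. Let $E_0,\dots,E_k$ be corresponding simple subquotients. By Burnside's theorem, $F_{n_0}\cA_0$ maps onto $\End(E_0)$ for some $n_0$.

Let $\mu$ be the $j$-th step, and write $b_{-\mu}=\sum d_i^+d_i^-$ as above. It acts on $E_j$ by a scalar $s\ne0$. For $\varphi\in\End(E_j)$ we have
\[
s^2\varphi=\sum_{i,i'}d_i^+\,(d_i^-\varphi\,d_{i'}^+)\,d_{i'}^-,\qquad d_i^-\varphi\,d_{i'}^+\in\End(E_{j-1}).
\]
By induction, $F_n\cA_0$ maps onto $\End(E_k)$ for $n=n_0+n_1k$, where $n_1$ depends only on $\Theta$. By Fact \ref{fact:GR}, so does $F_nU(\fg)^H$.

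The kernel of the action of $U(\fg)^H$ on $E_k$ contains $I^H$, $(U(\fg)\fh)^H$, and a maximal ideal of $Z(\fg)$. Hence $(\dim E_k)^2$ is at most the dimension of the part of degree $\le n$ of
\[
\bigl(S(\fg)\big/(\gr I,\ \fh,\ S(\fg)^{G_\C}_+)\bigr)^H.
\]
This graded ring has Krull dimension $2d(I)$, and the lemma follows.
\end{proof}

\subsection{Polynomiality}

Hilbert's theorem would give the first part of the next proposition for large $k$. We need it for all $k\ge0$, so that the walls do not depend on $M$.

\begin{proposition}\label{prop:ray}
Let $\mu$ be a step, and suppose $\dim M_\lambda<\infty$. Put $h(k)=\dim M_{\lambda+k\mu}$.

\noindent{\rm(1)} If the move from $\lambda+k\mu$ to $\lambda+(k+1)\mu$ is free for all $k\ge0$, then $h$ is a polynomial on $\N=\{0,1,2,\dots\}$.

\noindent{\rm(2)} If it is free for all $k\in\Z$, then $h$ is constant on $\Z$.
\end{proposition}

\begin{proof}
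Consider the $\N$-graded algebra $S=\bigoplus_{k\ge0}\cA_{k\mu}$ and its module $L=\bigoplus_{k\ge0}M_{\lambda+k\mu}$. By Lemma \ref{lem:move}, $L=SL_0$ and each $L_k$ is finite-dimensional. A subscript $k$ on $\Hom$ or $\Ext$ refers to maps that raise degrees by $k$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:vanish}
\Ext^i_S(S/S_{\ge n},L)_k=0\qquad(i\ge0,\ n\ge1,\ k\ge0).
\end{equation}
Put $b=\prod_{j=0}^{n-1}b_\mu(\,\cdot+j\mu)$ and $s=b(\lambda+k\mu)$, so that $s\neq0$. By \eqref{eq:shift} and induction on $n$, we can write $b=\sum_ie_i^-e_i^+$ with $e_i^\pm\in\cA_{\pm n\mu}$.

On any graded $S$-module, let $\zeta$ act in degree $j$ by $b(\,\cdot-j\mu)$. By \eqref{eq:shift}, $\zeta$ is an endomorphism of the identity functor. So it acts on $\Ext$ groups in the same way through either argument. On the shifted module $L(k)$ it is the scalar $s$. On $S_{\ge n}$ it is right multiplication by $b$, which factors through a free module as
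\[
a\longmapsto(ae_i^-)_i\longmapsto\sum_iae_i^-e_i^+.
\]
Hence $\Ext^i_S(S_{\ge n},L)_k=0$ for $i\ge1$.

The natural map $L_k\to\Hom_S(S_{\ge n},L)_k$ is bijective, with inverse $\varphi\mapsto s^{-1}\sum_ie_i^-\varphi(e_i^+)$. The claim now follows from the long exact sequence.

\emph{Step 2.} Give $S$ the order filtration and $L$ the filtration $F_\bullet S\cdot L_0$. Put $\bar S=\gr S$ and $\bar L=\gr L$. Then $\bar S$ is a finitely generated commutative algebra, generated by $\bar S_0$ and $\bar S_1$. The module $\bar L$ is generated by $\bar L_0$, and $\dim\bar L_k=h(k)$. In particular, $\bar S_0$ acts on $\bar L$ through a finite-dimensional quotient.

The local cohomology of $\bar L$ with respect to $\bar S_{>0}$ is
\[
H^i_+(\bar L)=\varinjlim_n\Ext^i_{\bar S}(\bar S/\bar S_{\ge n},\bar L).
\]
For fixed $i$ and $k\in\Z$, the limit in degree $k$ is attained for $n\gg0$. Indeed, $\Ext^\bullet_{\bar S}(\bar S_{\ge n}/\bar S_{>n},\bar L)_k$ is the abutment of a spectral sequence with terms
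\[
\Ext^a_{\bar S_0}\bigl(\bar S_n,\ \Ext^{a'}_{\bar S}(\bar S_0,\bar L)_{n+k}\bigr).
\]
Each module $\Ext^{a'}_{\bar S}(\bar S_0,\bar L)$ is finitely generated and killed by $\bar S_{>0}$, so it vanishes in large degrees.

\emph{Step 3.} Fix $k\ge0$. Choose $e$ with $H^i_+(\bar L)=0$ for $i\ge e$, and then $n$ so large that the limit is attained in degree $k$ for all $i\le e$. Take a resolution $P_\bullet$ of $S/S_{\ge n}$ by finitely generated, graded, filtered free modules, such that $\gr P_\bullet$ resolves $\bar S/\bar S_{\ge n}$.

The filtered complex $\Hom_S(P_\bullet,L)_k$ has finite-dimensional terms, and is exact by \eqref{eq:vanish}. So its spectral sequence converges to zero. In total degree $i\le e$, the first page is $H^i_+(\bar L)_k$. As this vanishes for $i=e$, the terms of total degree less than $e$ cancel among themselves. Thus
\[
\sum_i(-1)^i\dim H^i_+(\bar L)_k=0.
\]
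By the Grothendieck--Serre formula \cite[Thm.~4.4.3]{BH}, this sum is the difference between $h(k)$ and the value at $k$ of the Hilbert polynomial of $\bar L$. This proves (1).

\emph{Step 4.} Under the hypothesis of (2), part (1) applies at every point $\lambda-j\mu$. So $h$ is a polynomial on $\Z$. Let $k<0$ and $n\gg0$. As in Step 1, $M_{\lambda+k\mu}$ embeds in $\Hom_S(S_{\ge n},L)_k$. Let $\mathcal F$ be the sheaf on $\operatorname{Proj}\bar S$ defined by $\bar L$; its support is projective. Then
\[
h(k)\le\dim\Hom_{\bar S}(\bar S_{\ge n},\bar L)_k=\dim H^1_+(\bar L)_k=\dim H^0(\mathcal F(k)).
\]
A general element of $\bar S_1$ is a non-zero-divisor on $\mathcal F$, so the right-hand side is at most $\dim H^0(\mathcal F)$. A polynomial that is bounded on the negative integers is constant.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

It remains to pass from rays to cells, and then to bound the number of polynomials.

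\subsection{Proof of Theorem \ref{thm:GH} (1)}\label{sec:cells}

There are finitely many $\cB$-cones, and they are rational. In each of them choose a basis of its linear span consisting of steps. Let $\Theta$ be the set of all these steps and their negatives. Choose $N_0$ such that the numbers $r_j$ in \eqref{eq:b}, for all $\mu\in\Theta$, lie in $\frac1{N_0}\Z\cap[-N_0,N_0]$.

For $\lambda\in\fj^*$ put $\cB(\lambda)=\{\beta\in\cB:\lambda(\beta)\in\frac1{N_0}\Z\}$. Define a polyhedron $P(\lambda)\subset\Lambda_\R$ by imposing on $x$, for each $\beta\in\cB(\lambda)$, the condition
\[
\begin{cases}
x(\beta)=\lambda(\beta)&\text{if }|\lambda(\beta)|\le N_0,\\
\pm x(\beta)\ge N_0&\text{if }\pm\lambda(\beta)>N_0.
\end{cases}
\]
It contains $\re\lambda$, and only finitely many polyhedra arise. The recession cone $C$ of $P=P(\lambda)$ is a $\cB$-cone. Let $\theta_1,\dots,\theta_s$ be the steps chosen in $C$.

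The polyhedron $P$ is the sum of $C$ and a compact set, so it is bounded modulo the span of $C$. We can therefore choose a multiple $N$ of $N_0$ such that, for each of the finitely many $P$,
\begin{equation}\label{eq:period}
(P-P)\cap N\Lambda\subset\Z\theta_1+\dots+\Z\theta_s.
\end{equation}
This $N$ depends only on $(G_\C,H_\C)$.

Consider the orthant $O(\lambda)=\lambda+\N\theta_1+\dots+\N\theta_s$. If $\beta\in\cB(\lambda)$ and $\theta_i(\beta)\ne0$, then $|x(\beta)|>N_0$ for all $x\in O(\lambda)$. If $\beta\notin\cB(\lambda)$, then $x(\beta)\notin\frac1{N_0}\Z$ for all $x\in O(\lambda)$. By \eqref{eq:b}, every move by some $\theta_i$ inside $O(\lambda)$ is therefore free.

Let $M$ be a weight module. By Lemma \ref{lem:move}, the function $x\mapsto\dim M_x$ on $O(\lambda)$ is identically zero, identically infinite, or finite and positive. In the last case it is a polynomial in each of the $s$ coordinates separately, by Proposition \ref{prop:ray} (1). It grows at most like the $c$-th power of the distance, by Lemmas \ref{lem:dim} and \ref{lem:growth} with $I=0$. So the degree in each coordinate is at most $c$. By interpolation the function is a polynomial, and its total degree is at most $c$.

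Let $\lambda'$ lie in the $N$-cell of $\lambda$. Then $P(\lambda')=P(\lambda)$, and $\lambda'-\lambda\in\sum\Z\theta_i$ by \eqref{eq:period}. So $O(\lambda)\cap O(\lambda')$ is again an orthant. Hence the same alternative holds on $O(\lambda)$ and $O(\lambda')$, with the same polynomial. By Proposition \ref{prop:module}, this proves Theorem \ref{thm:GH} (1), and with it Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:GH} (2)}\label{sec:uniform}

Write $\bar\lambda$ for the family $(\lambda(\beta))_{\beta\in\cB(\lambda)}$. An equality $\bar\lambda=\bar\lambda_1$ is understood to include $\cB(\lambda)=\cB(\lambda_1)$. Let $\Sigma(\lambda)\subset\fj^*$ be the annihilator of $\cB(\lambda)$. It has a basis contained in $\Theta$. For $\theta\in\Theta\cap\Sigma(\lambda)$, every move by $\theta$ in $\lambda+\Lambda$ is free.

\begin{lemma}\label{lem:simple}
Fix $\lambda_1\in\fj^*$. The finite-dimensional simple $\cA_0$-modules whose weight $\lambda$ satisfies $\bar\lambda=\bar\lambda_1$ have bounded dimension.
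\end{lemma}

\begin{proof}
Let $\Omega_n\subset\lambda_1+\Sigma(\lambda_1)$ be the set of points that are weights of $n$-dimensional simple $\cA_0$-modules. It is constructible, because $\cA_0$ is finitely generated.

Let $E$ be an $n$-dimensional module as in the statement. Apply Lemma \ref{lem:move} and Proposition \ref{prop:ray} (2) to the weight module $\cA\otimes_{\cA_0}E$. They show that $\Omega_n$ contains the translates of $\lambda$ by the lattice generated by $\Theta\cap\Sigma(\lambda_1)$. So $\Omega_n$ is Zariski dense, and contains a dense open set. Since $\C$ is uncountable, there is a point $x$ that lies in $\Omega_n$ for every such $n$.

It suffices to show that $\cA_0/\cA_0\fm_x$ has finitely many maximal two-sided ideals. By Fact \ref{fact:GR}, this algebra is $(U_x/(\fh U_x+U_x\fh))^H$, where $U_x$ is the quotient of $U(\fg)$ by the infinitesimal character $x$. The bimodule $U_x$ is a Harish-Chandra module of finite length for $G_\C$, regarded as a real group. By Fact \ref{fact:Ki} for the pair of real groups $(G_\C,H_\C)$, the algebra $\cA_0/\cA_0\fm_x$ has finite length as a bimodule over itself. The lemma follows.
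\end{proof}

Let $M$ be the weight module for $m$ or $m_0$. Suppose $\lambda$ is dominant and $\dim M_\lambda<\infty$. Then $M_\lambda$ is a quotient of $H_0(\fh,K_H;(\Pi_\lambda)_K)$; for $m$ this holds because the $K$-finite vectors are dense. By Fact \ref{fact:Ki} and Lemma \ref{lem:simple},
\begin{equation}\label{eq:bound}
\dim M_\lambda\text{ is bounded in terms of }(G,H)\text{ and }\bar\lambda\text{ alone.}
\end{equation}

Fix one of the finitely many possibilities for the pair $(\cB(\lambda),P(\lambda))$. The points $\bar\lambda$ lie in a fixed lattice, and $P$ is bounded modulo the span of the $\theta_i$. So they fall into finitely many classes modulo $\sum\Z\theta_i$. For each class that contains some $\bar\lambda$ with $\lambda$ dominant, fix such a dominant weight $\lambda_1$.

Given $\lambda$ and $M$ as above, there is $\lambda'\in\lambda+\sum\Z\theta_i$ with $\bar\lambda'=\bar\lambda_1$ for one of these $\lambda_1$. The polynomial that gives $\dim M_x$ on $O(\lambda)$ also gives it on $O(\lambda')$. It is determined by its values at the points $\lambda'+\sum k_i\theta_i$ with $0\le k_i\le c$. These points are dominant, because $\cB(\lambda)$ contains the coroots that are integral on $\lambda$. By \eqref{eq:bound}, the values are bounded non-negative integers.

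By Proposition \ref{prop:ray} (2), the polynomial is invariant under translation by $\Sigma(\lambda)$. So it is a polynomial in the coordinates $x(\beta)$, $\beta\in\cB(\lambda)$, on a fixed rational affine subspace. We have shown that there are finitely many possibilities for it, all with rational coefficients. Extend each of them to a rational polynomial of the same degree in these coordinates. The numbers $\lambda(\beta)$, $\beta\in\cB(\lambda)$, are real, so $\dim M_\lambda=O((1+|\re\lambda|)^c)$. This proves Theorem \ref{thm:GH} (2), and with it Theorem \ref{thm:finite}. \qed

\subsection{Proof of Corollary \ref{cor:small}}

Take the pair $(G\times G',\operatorname{diag}G')$, and a coherent family of $G$ through $\Pi$. Repeat Sections \ref{sec:cells} and \ref{sec:uniform} inside the affine space $\{\lambda\}\times\fj'^*$, with the lattice $\Lambda'$. That is, intersect the polyhedra with $\{\re\lambda\}\times\Lambda'_\R$, and choose the steps in the intersections of the $\cB$-cones with $\Lambda'_\R$. There are still finitely many polyhedra, so the arguments apply unchanged, with constants that now depend on $\lambda$.

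All the representations that occur have the form $\Pi\mathbin{\widehat\otimes}\pi_\nu^\vee$. They are annihilated by $I=\Ann\Pi\otimes U(\fg')$, and $d(I)=d(\Pi)$. By Lemma \ref{lem:growth}, the polynomials have degree at most $d(\Pi)$. This proves (1). Under the hypothesis of (2), each polynomial is bounded on an orthant, and hence constant on it. \qed

\end{document}
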